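\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Tm}{T_{\max}}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newtheorem{To}{Theorem}[section]
\newtheorem{prop}[To]{Proposition}
\newtheorem{lem}[To]{Lemma}
\newtheorem{cor}[To]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[To]{Remarks}

\title[Sharp bounds and infinite time blowup]{Sharp bounds and infinite time blowup for global solutions of the subcritical nonlinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we determine how large a global solution of $u_t=\Delta u+|u|^\alpha u$ on $\R^N$ can become in the Sobolev subcritical range $(N-2)\alpha<4$, with no sign or symmetry condition. If $|u(0,x)|\le K(1+|x|)^{-\gamma}$ with $0\le\gamma<N/(\alpha+2)$, then $\|u(t)\|_\infty\le Ct^\sigma$ for large $t$, where
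$\sigma=\frac{2(N-1)-\gamma(\alpha+4)}{2(4-(N-2)\alpha)}$, and this rate is attained. In particular, for every $N\ge2$ and every subcritical $\alpha$, there are arbitrarily small initial values in $C_0(\R^N)$ whose solutions are global and unbounded. All global solutions with initial value in $L^q\cap L^\infty$ are bounded if and only if $2(N-1)q\le N(\alpha+4)$.

The upper bound is a case of a universal estimate, which we derive from a new monotonicity formula. The lower bound comes from a global solution which dominates, at the origin and at all times, every global radial solution with compactly supported initial value below a given envelope.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the large time behavior of solutions of the nonlinear heat equation
\begin{equation}\label{NLH}
u_t=\Delta u+|u|^\alpha u,
\end{equation}
where $u=u(t,x)\in\R$, $t>0$, $x\in\R^N$. Unless otherwise stated, we assume that
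\begin{equation}\label{sub}
N\ge1,\qquad \alpha>0,\qquad (N-2)\alpha<4 .
\end{equation}
For $u_0\in L^\infty(\R^N)$, the integral equation
\begin{equation}\label{int}
u(t)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}\big(|u(s)|^\alpha u(s)\big)\,ds
\end{equation}
has a unique maximal solution, which is bounded on $[0,T]\times\R^N$ for $T<\Tm(u_0)$ and classical for $t>0$. It is called global if $\Tm(u_0)=\infty$. We write $C_0(\R^N)$ for the continuous functions vanishing at infinity.

A nonnegative initial value which decays more slowly than $|x|^{-2/\alpha}$ never gives a global solution \cite{LN}. Dickstein \cite{D} and Tayachi and Weissler \cite{TW} proved blowup and life span results of this kind for sign-changing initial values which are comparable at infinity, on $\R^N$ or on a sector, to a positive homogeneous function. Initial values which decay slowly but keep oscillating escape these criteria, and some of them give global solutions. Our aim is to find out what such solutions can do, and above all whether they are bounded.

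Under \eqref{sub}, the known results all point towards boundedness. On a bounded domain every global solution is bounded, and the bound depends only on the size of the initial value \cite{CL,G,Q1}. On $\R^N$, a global solution tends to zero if its initial value has Gaussian decay \cite{K}, or is square integrable \cite{S1}, or is radial with finitely many sign changes \cite{BPQ}. The same is true for all nonnegative solutions, by Quittner's Liouville theorem \cite{Q2} and \cite{PQS}. To our knowledge, unbounded global solutions have been found only when $(N-2)\alpha\ge4$. See \cite{PY1,PY2,dPMW,HTZ}, and \cite{S2,QS} for accounts of this question.

We show that subcriticality does not prevent infinite time blowup, and we find the exact threshold and the exact rate. They are governed by the exponents
\[
\gamma_*=\frac{2(N-1)}{\alpha+4},\qquad q_*=\frac N{\gamma_*},\qquad \theta=\frac{\alpha+4}{4-(N-2)\alpha},
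\]
where $q_*=\infty$ if $N=1$. By \eqref{sub}, we have $\gamma_*<N/(\alpha+2)<2/\alpha$.

\begin{To}\label{thmain}
Let $0\le\gamma<N/(\alpha+2)$ and set $\sigma=\theta(\gamma_*-\gamma)/2$. There exist $c,C>0$, depending only on $N,\alpha,\gamma$, such that the following holds for every $K>0$.
\begin{itemize}
\item[(i)] Every global solution of \eqref{int} with $|u_0(x)|\le K(1+|x|)^{-\gamma}$ satisfies
\[
\|u(t)\|_\infty\le CK^\theta t^\sigma\quad\text{for all large }t.
\]
\item[(ii)] There is a global radial solution of \eqref{int} with $|u_0(x)|\le K(1+|x|)^{-\gamma}$ such that
\[
u(t,0)\ge cK^\theta t^\sigma\quad\text{for all large }t.
\]
\end{itemize}
In particular, if $N\ge2$ and $\gamma<\gamma_*$, the solution in {\rm(ii)} blows up in infinite time.
\end{To}

This settles the boundedness question in all Lebesgue spaces.

\begin{cor}\label{corLq}
Let $1\le q\le\infty$.
\begin{itemize}
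\item[(i)] If $N\ge2$ and $q\le q_*$, every global solution with $u_0\in L^q\cap L^\infty$ satisfies $\|u(t)\|_\infty\to0$ as $t\to\infty$.
\item[(ii)] If $N\ge2$ and $q>q_*$, there exist $u_0\in L^q\cap C_0(\R^N)$, with $\|u_0\|_q+\|u_0\|_\infty$ arbitrarily small, such that $u$ is global and $\|u(t)\|_\infty\to\infty$ as $t\to\infty$.
\item[(iii)] If $N=1$, every global solution satisfies $\sup_{t>0}\|u(t)\|_\infty\le C(\alpha)\|u_0\|_\infty$. If moreover $u_0\in C_0(\R)$, then $\|u(t)\|_\infty\to0$.
\end{itemize}
\end{cor}

\begin{rems}$\;$
\begin{itemize}
\item[(i)] For $N=2$ and $\gamma=0$ the rate is $t^{1/4}$, whatever the value of $\alpha>0$. Adding dummy variables gives unbounded global solutions with bounded initial values for all $N\ge2$ and all $\alpha>0$. So, for any $\alpha>0$, all global solutions of \eqref{int} are bounded if and only if $N=1$.
\item[(ii)] The exponent $\gamma_*$ is not given by scaling. It is the classical decay rate of the oscillating radial stationary solutions of \eqref{NLH}, see \cite{F}.
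\end{itemize}
\end{rems}

Theorem \ref{thmain} follows from two more general results. The first applies to all solutions, global or not. Giga and Kohn \cite{GK} and Giga, Matsui and Sasayama \cite{GMS} proved that $\|u(t)\|_\infty\le C(\Tm-t)^{-1/\alpha}$ when $\Tm<\infty$, with $C$ depending on the solution. See \cite{MTZ} for general domains. We obtain the optimal dependence of the bound on the initial value and on the time. Set
\[
A_q(t,u_0)=\sup_{a\in\R^N}\Big(t^{-N/2}\int_{|x-a|<\sqrt t}|u_0(x)|^q\,dx\Big)^{1/q}.
\]

\begin{To}[universal estimate]\label{thupper}
Let $\alpha+2<q<\infty$. There exists $C=C(N,\alpha,q)$ such that, for all $u_0\in L^\infty(\R^N)$ and $0<t<\Tm(u_0)$,
\begin{equation}\label{univ}
\|u(t)\|_\infty\le C\Big[t^{-1/\alpha}+\big(\Tm(u_0)-t\big)^{-1/\alpha}+\big(t^{\gamma_*/2}A_q(t,u_0)\big)^\theta\Big].
\end{equation}
The second term is absent if $u$ is global.
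\end{To}

The second result gives a lower bound of the same form as the last term of \eqref{univ}, for a single solution and an arbitrary decreasing envelope.

\begin{To}\label{thlower}
There exist $c,C>0$, depending only on $N$ and $\alpha$, with the following property. For every continuous nonincreasing $\psi:[0,\infty)\to(0,\infty)$, there is a global radial solution of \eqref{int} with $|u_0(x)|\le\psi(|x|)$ such that
\[
u(t,0)\ge c\big(t^{\gamma_*/2}\psi(\sqrt t)\big)^\theta\qquad\text{whenever}\quad t^{1/\alpha}\psi(\sqrt t)\ge C.
\]
\end{To}

\begin{rems}$\;$
\begin{itemize}
\item[(i)] Letting the initial time tend to $-\infty$ in \eqref{univ} gives a Liouville theorem without sign condition: a bounded solution of \eqref{NLH} on $\R\times\R^N$ with $\sup_t\|u(t)\|_q<\infty$ for some $q<q_*$ is zero.
\item[(ii)] The solutions with highly singular initial values constructed in \cite{TW} belong to $C_0(\R^N)$ for $t>0$. Thus Theorem \ref{thupper} applies to them from any positive time on.
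\item[(iii)] By Theorem \ref{thlower}, part (ii) of Theorem \ref{thmain} holds for all $0\le\gamma<2/\alpha$. We do not prove a matching upper bound for $\gamma\ge N/(\alpha+2)$, where all global solutions decay.
\end{itemize}
\end{rems}

Here are the ideas behind the proofs. We use a Gaussian weighted energy, as in \cite{GK}, but our weight has diffusivity $1+4/\alpha$ instead of $1$. With this choice the scale invariant energy decays exponentially in logarithmic time, at the optimal rate, until it falls below a universal constant. The weight was suggested by a formal computation which plays no role in the proofs. The phase of a rapidly oscillating solution evolves by the normalized $\nu$-Laplacian with $\nu=2+4/\alpha$, and the fundamental solution of that operator is $|x|^{1/\theta}$.

The unbounded solutions may be pictured as concentric rings of alternating sign, which drift inwards and pile up without cancelling. We select them with the Borsuk--Ulam theorem. The parametrization of step functions that we use is that of Hobby and Rice \cite{HR}, and the extremal property is modeled on that of perfect splines in approximation theory \cite{P}. We also use Matano's lap number argument \cite{M} and Kavian's energy in forward similarity variables \cite{K}. Symmetry and zero number arguments have been combined before to find nodal stationary solutions, for instance in \cite{WW}.

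Section \ref{sapriori} contains the monotonicity formula and the proof of Theorem \ref{thupper}. In Section \ref{sextremal} we construct the extremal global solutions. In Section \ref{sblowup} we bound them from below, and we prove Theorems \ref{thlower} and \ref{thmain} and Corollary \ref{corLq}.

\section{A priori estimates}\label{sapriori}

The goal of this section is Theorem \ref{thupper}. From now on, $f(u)=|u|^\alpha u$, $F(u)=|u|^{\alpha+2}/(\alpha+2)$, and
\[
\nu=2+\frac4\alpha,\qquad \delta=\frac1\theta=\frac{\nu-N}{\nu-1},\qquad \beta=\frac2{\alpha+2}<1 .
\]
Condition \eqref{sub} says that $\nu>N$. We have $0<\delta\le1$ and
\begin{equation}\label{exps}
\nu\delta=\nu-N+\delta,\qquad \alpha\gamma_*=2(1-\delta),\qquad \frac1\nu=\frac12-\frac1{\alpha+2}=\frac{1-\beta}2 .
\end{equation}
Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $N$, $\alpha$ and, where it appears, $q$.

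We recall some standard facts. Equation \eqref{NLH} is invariant under $u\mapsto\lambda^{2/\alpha}u(\lambda^2t,\lambda x)$. Since $f'$ is locally H\"older continuous, $\nabla u$, $\nabla^2u$, $u_t$ and $\nabla u_t$ are continuous, and bounded for $t$ in compact subsets of $(0,\Tm)$. Next,
\begin{equation}\label{local}
|u(t)|\le\Big(1-\alpha\int_0^t\big\|e^{s\Delta}|u_0|\big\|_\infty^\alpha\,ds\Big)^{-1/\alpha}e^{t\Delta}|u_0| ,
\end{equation}
and $t<\Tm(u_0)$, as long as the quantity in parentheses is positive. Indeed, the right-hand side is a supersolution. (The same integral drives the local theory in \cite{TW}.) Finally, two solutions bounded by $M$ on $[0,T]$ satisfy
\begin{equation}\label{diff}
|u(t)-\tilde u(t)|\le e^{(\alpha+1)M^\alpha t}\,e^{t\Delta}|u_0-\tilde u_0|,\qquad 0<t\le T.
\end{equation}

Fix $a\in\R^N$ and a finite $t_1\in(0,\Tm(u_0)]$. For $0<t<t_1$, set $\tau=t_1-t$ and
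\begin{equation}\label{phi}
\phi=\tau^{-\delta/2}\exp\Big(-\frac{|x-a|^2}{4(\nu-1)\tau}\Big),\qquad \chi=\phi_t-\Delta\phi,\qquad Z=\frac{x-a}{2(\nu-1)\tau}.
\end{equation}
Let $\E=\frac12|\nabla u|^2-F(u)$ be the energy density.

\begin{prop}[monotonicity formula]\label{mono}
For $0<t<t_1$,
\[
\frac d{dt}\int\E\phi=-\int u_t^2\phi-\int\big(|Z|^2|\nabla u|^2-(Z\cdot\nabla u)^2\big)\phi-\frac1{\alpha+2}\int\Big(uu_t\chi-\frac12u^2\Delta\chi\Big).
\]
\end{prop}

\begin{proof}
Multiplying \eqref{NLH} by $u_t$ and by $\nabla u$ gives
\[
\E_t=\operatorname{div}(u_t\nabla u)-u_t^2,\qquad u_t\nabla u=\operatorname{div}(\nabla u\otimes\nabla u)-\nabla\E .
\]
After two integrations by parts, we obtain
\begin{equation}\label{m1}
\frac d{dt}\int\E\phi=-\int u_t^2\phi+\int\E\chi+\int\nabla^2\phi(\nabla u,\nabla u).
\end{equation}
Multiplying \eqref{NLH} by $u$ shows that $Q:=uu_t-\frac12\Delta(u^2)$ equals $|u|^{\alpha+2}-|\nabla u|^2$. Hence
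\begin{equation}\label{virial}
\E=\frac1\nu|\nabla u|^2-\frac Q{\alpha+2}=\frac1\nu|u|^{\alpha+2}-\frac Q2 .
\end{equation}
On the other hand,
\[
\nabla^2\phi=\Big(Z\otimes Z-\frac{\rm Id}{2(\nu-1)\tau}\Big)\phi,\qquad \phi_t=\Big(\frac\delta{2\tau}-(\nu-1)|Z|^2\Big)\phi .
\]
Since $\delta(\nu-1)+N=\nu$, it follows that $\chi=\nu\big(\frac1{2(\nu-1)\tau}-|Z|^2\big)\phi$. Therefore
\[
\frac1\nu|\nabla u|^2\chi+\nabla^2\phi(\nabla u,\nabla u)=-\big(|Z|^2|\nabla u|^2-(Z\cdot\nabla u)^2\big)\phi .
\]
It remains to substitute the first expression in \eqref{virial} into the term $\int\E\chi$ of \eqref{m1}.
\end{proof}

The last integral in the formula has no sign, but it is of lower order. To exploit this, write $\langle g\rangle=\int g\phi\big/\int\phi$ and consider
\[
E=\tau^{\nu/2}\langle\E\rangle,\qquad P=\tau^{\nu/2}\langle|u|^{\alpha+2}\rangle,\qquad D=\tau^{1+\nu/2}\langle u_t^2\rangle,\qquad I=\tau^{2/\alpha}\langle u^2\rangle .
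\]

\begin{prop}\label{morrey}
We have $E\ge-C$ for $0<t<t_1$. Moreover, if $r>0$ and $0<t_0\le t_1-2r^2$, then
\begin{equation}\label{mor}
\int_{t_1-2r^2}^{t_1-r^2}\int_{|x-a|<r}\big(r^2u_t^2+|u|^{\alpha+2}\big)\le Cr^{N+2-\nu}\Big(1+r^{\nu\delta}\int|\nabla u(t_0)|^2\phi(t_0)\Big).
\end{equation}
\end{prop}

\begin{proof}
We regard $E,P,D,I$ as functions of $s=-\log\tau\in(-\log t_1,\infty)$. Let $\mu=\nu\delta/2$. By \eqref{exps}, $\int\E\phi$ is a fixed positive multiple of $e^{\mu s}E$.

Each of $\tau\phi_t/\phi$, $\tau\Delta\phi/\phi$ and $\tau^2\Delta\chi/\phi$ is a polynomial in $y=(x-a)/\sqrt\tau$. For any fixed polynomial $\pi$, H\"older's inequality gives $\tau^{2/\alpha}\langle u^2|\pi(y)|\rangle\le CP^\beta$. Thus Proposition \ref{mono} and the second expression in \eqref{virial} yield
\[
E'+\mu E\le-D+C\sqrt{DP^\beta}+CP^\beta,\qquad \frac1\nu P\le E+C\sqrt{DP^\beta}+CP^\beta .
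\]
Since $\beta<1$, the second inequality implies
\begin{equation}\label{PD}
P\le C(1+E_++D).
\end{equation}
We insert \eqref{PD} in $E'+\mu E\le-\frac12D+CP^\beta$ and absorb the term $D^\beta$. This gives
\begin{equation}\label{ode}
E'+\mu E+\tfrac14D\le C(1+E_+^\beta).
\end{equation}
On any interval where $E\ge1$, the function $Y=E^{1-\beta}$ satisfies $Y'+(1-\beta)\mu Y\le C$. Hence, with $s_0=-\log(t_1-t_0)$,
\begin{equation}\label{Eup}
E(s)\le C\big(1+E_+(s_0)e^{-\mu(s-s_0)}\big)\le C\Big(1+e^{-\mu s}\int|\nabla u(t_0)|^2\phi(t_0)\Big),\qquad s\ge s_0 .
\end{equation}

For the lower bound we argue as in \cite{GK}. We have $\frac d{dt}\int u^2\phi=2\int Q\phi+\int u^2(\phi_t+\Delta\phi)$ and $I\le P^\beta$. So \eqref{virial} gives
\[
I'\ge\frac4\nu P-4E-CP^\beta\ge\frac2\nu I^{1/\beta}-4E-C .
\]
Suppose that $E(s_1)=-L$ with $L$ large. By \eqref{ode}, $E\le-e^{-\mu}L+C$ on $[s_1,s_1+1]$. So $I'\ge\frac2\nu I^{1/\beta}+cL$ on that interval, whence $1\le\int_0^\infty(\frac2\nu z^{1/\beta}+cL)^{-1}dz$. This forces $L\le C$.

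We now integrate \eqref{ode} and \eqref{PD} over $[s,s+1]$ and use both bounds on $E$. It follows that $\int_s^{s+1}(D+P)$ is bounded by a multiple of the right-hand side of \eqref{Eup}. The choice $e^{-s}=2r^2$ gives \eqref{mor}.
\end{proof}

Integral bounds become pointwise bounds through a rescaling argument in the manner of \cite{G,PQS}.

\begin{lem}\label{point}
Let $u$ be a bounded classical solution of \eqref{NLH} on $[-2,0]\times\R^N$. Suppose that
\begin{equation}\label{morM}
\int_{t-r^2}^{t}\int_{|x-a|<r}\big(r^2u_t^2+|u|^{\alpha+2}\big)\le Mr^{N+2-\nu}
\end{equation}
for all $a\in\R^N$, $-1\le t\le0$ and $0<r\le1$. Then $\|u(0)\|_\infty\le C(N,\alpha,M)$.
\end{lem}

\begin{proof}
Otherwise there are such solutions $u_j$ with $S_j=\sup_{-1\le t\le0}(1+t)^{1/\alpha}\|u_j(t)\|_\infty\to\infty$. Choose $(t_j,x_j)$ with $(1+t_j)^{1/\alpha}|u_j(t_j,x_j)|\ge S_j/2$, and let $\lambda_j=|u_j(t_j,x_j)|^{-\alpha/2}$. Then $\lambda_j\to0$ and $L_j=(1+t_j)/\lambda_j^2\to\infty$. The solutions $\lambda_j^{2/\alpha}u_j(t_j+\lambda_j^2t,x_j+\lambda_jx)$ are bounded by $2^{1+1/\alpha}$ for $-L_j/2\le t\le0$.

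By parabolic regularity, a subsequence converges in $C^1_{\rm loc}$ to a solution $U$ on $(-\infty,0]\times\R^N$ with $|U(0,0)|=1$. By scale invariance, $U$ satisfies \eqref{morM} with $t=0$, $a=0$ and every $r>0$. Since $\nu>N$, letting $r\to\infty$ shows that $U_t\equiv0$. Then $\int_{|x|<r}|U|^{\alpha+2}dx\le Mr^{N-\nu}\to0$, so $U\equiv0$. This is a contradiction.
\end{proof}

Estimate \eqref{mor} involves $\nabla u$, whereas \eqref{univ} involves only the size of $u_0$. The next lemma bridges this gap.

\begin{lem}\label{layer}
Let $\alpha+2<q<\infty$, let $R\ge1$, and let $\varrho$ be the probability density proportional to $e^{-|x|/R}$. Suppose that $u_0\in L^\infty(\R^N)$, $\int|u_0|^q\varrho\le1$ and $\Tm(u_0)>1$. Then $\int|\nabla u(t_0)|^2\varrho\le C$ for some $t_0\in(0,1/2]$, where $C$ does not depend on $R$ or $u_0$.
\end{lem}

\begin{proof}
In this proof all norms are taken with respect to $\varrho\,dx$, and $0<t\le1$. Let $v=e^{t\Delta}u_0$ and $z=u-v$, so that $z_t=\Delta z+f(u)$. We have $|\nabla\varrho|\le\varrho$ and $\varrho(x+y)\le e^{|y|}\varrho(x)$. By Minkowski's inequality,
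\[
\|v\|_q+\sqrt t\,\|\nabla v\|_q+t\|v_t\|_q\le C .
\]
Since $\|\nabla u\|_\infty=O(t^{-1/2})$, formula \eqref{int} shows that $z$ and $\nabla z$ tend uniformly to $0$ as $t\to0$ and that $z_t$ is bounded. These last facts are used only qualitatively. For this proof, set
\[
I=\|z\|_2^2,\quad X=\|\nabla z\|_2^2,\quad P=\|u\|_{\alpha+2}^{\alpha+2},\quad D=\|z_t\|_2^2,\quad B=\int_0^tD,
\]
\[
H=\frac12X-\int\big(F(u)-F(v)\big)\varrho .
\]
Then $H(0+)=0$, $I\le tB$ and $I\le C(1+P^\beta)$.

Let $m=2+\alpha/2$. Multiplying the equation for $z$ by $z\varrho$, we get
\[
\tfrac12I'+mH\ge\Big(\frac m2-1\Big)X+\Big(1-\frac m{\alpha+2}\Big)P-\sqrt{IX}-CP^{\frac{\alpha+1}{\alpha+2}},
\]
and so
\begin{equation}\label{l1}
\tfrac12I'+mH\ge c(X+P)-C .
\end{equation}
As $I'\le2\sqrt{ID}$, it follows that
\begin{equation}\label{l2}
P\le C\big(1+H_++\sqrt{tBD}\big),\qquad \int_0^tX\le C\Big(1+\int_0^tH_++tB\Big).
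\end{equation}
Multiplying the equation by $z_t\varrho$ instead, we get
\begin{equation}\label{l3}
H'=-D-\int z_t\nabla z\cdot\nabla\varrho-\int\big(f(u)-f(v)\big)v_t\varrho\le-\tfrac12D+\tfrac12X+\int|f(u)-f(v)||v_t|\varrho .
\end{equation}

Because $q>\alpha+2$, we can fix $\eta\in(0,1/2)$ such that $\kappa:=\eta+\frac{\alpha+1-2\eta}{\alpha+2}\le1-\frac1q$. We have $|f(u)-f(v)|\le C|z|^{2\eta}(|u|+|v|)^{\alpha+1-2\eta}$. By H\"older's inequality and \eqref{l2}, the last integral in \eqref{l3} is at most
\[
Ct^{-1}I^\eta(1+P)^{\kappa-\eta}\le Ct^{\eta-1}(1+B+P)^\kappa\le Ct^{\eta-1}\big(1+H_++B^\kappa+(tBD)^{\kappa/2}\big).
\]
The function $B$ is nondecreasing, and
\[
\int_0^ts^{\eta-1+\kappa/2}D^{\kappa/2}ds\le B^{\kappa/2}\Big(\int_0^1s^{-1+\frac{\eta}{1-\kappa/2}}ds\Big)^{1-\kappa/2}=CB^{\kappa/2}.
\]
Integrating \eqref{l3} and using \eqref{l2}, we therefore obtain
\[
H+\tfrac12B\le C\Big(1+tB+B^\kappa+\int_0^ts^{\eta-1}H_+(s)\,ds\Big).
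\]
Since $\kappa<1$, the terms $tB$ and $B^\kappa$ can be absorbed for $t\le t_*$, where $t_*\in(0,1]$ depends only on $N,\alpha,q$. Gronwall's lemma then gives $H\le C$ on $(0,t_*]$.

By \eqref{l1}, $I'\ge cX+cI^{1/\beta}-C$ on $(0,t_*]$. As $I$ stays finite up to $t_*$, we must have $I(t_*/2)\le C$. Hence $\int_0^{t_*/2}X\le C$, and $X(t_0)\le C$ for some $t_0\in[t_*/4,t_*/2]$. Since also $\|\nabla v(t_0)\|_2\le C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thupper}]
Since $(\theta-1)/\alpha=\theta\gamma_*/2$, estimate \eqref{univ} is scale invariant. So we may take $t=1<T:=\Tm(u_0)$. Covering $\R^N$ by unit balls, we find $\Lambda$ with $1\le\Lambda\le C(1+A_q(1,u_0))$ such that
\[
\int|u_0(a+x)|^qe^{-|x|}dx\le\Lambda^q\int e^{-|x|}dx\qquad\text{for all }a\in\R^N.
\]
Fix $a$, and apply Lemma \ref{layer} with $R=\Lambda^{\alpha/2}$ to $\Lambda^{-1}u(\Lambda^{-\alpha}t,a+\Lambda^{-\alpha/2}x)$. This gives $t_0=t_0(a)\in(0,1/2]$ such that
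\[
\int|\nabla u(t_0)|^2e^{-|x-a|}dx\le C\Lambda^{\alpha+2}.
\]

Let $r_0^2=\frac18\min(\Lambda^{-\alpha\theta},T-1)$. Given $t\in[1-r_0^2,1]$ and $0<r\le r_0$, take $t_1=t+r^2<T$. Then $2r^2\le\frac14$ and $\frac38\le t_1-t_0\le\frac98$, so that $\phi(t_0)\le Ce^{-|x-a|}$. Also $r^{\nu\delta}\Lambda^{\alpha+2}\le1$. Thus \eqref{mor} gives \eqref{morM} for these $a,t,r$, with $M$ depending only on $N,\alpha,q$. Lemma \ref{point}, applied to $r_0^{2/\alpha}u(1+r_0^2t,r_0x)$, yields
\[
\|u(1)\|_\infty\le Cr_0^{-2/\alpha}\le C\big(\Lambda^\theta+(T-1)^{-1/\alpha}\big).\qedhere
\]
\end{proof}

\section{Extremal global solutions}\label{sextremal}

In this section we construct the solution of Theorem \ref{thlower}. Radial functions are identified with functions of $r=|x|$. We start with a compactness property.

\begin{lem}\label{closed}
Let $g_j\to g$ weak$^\star$ in $L^\infty(\R^N)$, and let $0<T\le\liminf_j\Tm(g_j)$, where $T=\infty$ is allowed. Then $\Tm(g)\ge T$, and the corresponding solutions converge locally uniformly on $(0,T)\times\R^N$.
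\end{lem}

\begin{proof}
Let $T'<T$. By \eqref{local} and Theorem \ref{thupper}, the solutions are uniformly bounded on $[0,T']\times\R^N$ for large $j$. By parabolic regularity, every subsequence has a further subsequence which converges locally uniformly on $(0,T']\times\R^N$. The limit is a bounded solution of \eqref{int} with initial value $g$, and we conclude by uniqueness.
\end{proof}

The next lemma provides solutions which oscillate with a prescribed amplitude at a prescribed time. We use the Borsuk--Ulam theorem in the following form. If $\mathcal O$ is a bounded symmetric open neighborhood of $0$ in $\R^k$, then every odd continuous map $\partial\mathcal O\to\R^{k-1}$ has a zero.

\begin{lem}\label{alt}
Let $T>0$ and $k\ge2$. Let $\xi\mapsto g_\xi$ be an odd continuous map from $\R^k$ into the radial functions of $L^1(\R^N)$. Assume that, for $\xi$ in any bounded set, the $g_\xi$ are uniformly bounded and supported in a fixed ball. Assume also that
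\[
\U=\{\xi\in\R^k;\ \Tm(g_\xi)>T\}
\]
is bounded. Let $h:(0,\infty)\to(0,\infty)$ be such that $1/h$ extends continuously to $[0,\infty)$ and, for some $C_h>0$,
\[
C_h^{-1}e^{-r^2/(8T)}\le h(r)\le C_h(1+r^{-\gamma_*}).
\]
Then there exist $\xi\in\U$ and $0<r_1<\dots<r_k$ such that the solution $u_\xi$ with initial value $g_\xi$ satisfies
\begin{itemize}
\item[(i)] $|u_\xi(T,r)|\le2h(r)$ for all $r>0$;
\item[(ii)] $|u_\xi(T,r_j)|>h(r_j)$ for all $j$, and the signs of the $u_\xi(T,r_j)$ alternate.
\end{itemize}
\end{lem}

\begin{proof}
If $\xi'\to\xi$, then $u_{\xi'}(t)\to u_\xi(t)$ in $L^\infty$ for small $t>0$, by \eqref{local} and \eqref{diff}. By continuous dependence in $L^\infty$, the set $\U$ is open, and $u_\xi$ is bounded on $[0,T]$ locally uniformly in $\xi\in\U$. The function $e^{-|x-y|^2/(4T)}/h(|x|)$ is bounded when $y$ stays bounded. So \eqref{diff} shows that $\xi\mapsto X_\xi=u_\xi(T)/h$ is continuous from $\U$ into the bounded continuous functions on $[0,\infty)$. Hence
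\[
\mathcal O=\{\xi\in\U;\ \|X_\xi\|_\infty<2\}
\]
is a bounded symmetric open neighborhood of $0$.

We have $\|e^{t\Delta}h\|_\infty\le CC_h(1+t^{-\gamma_*/2})$ and $\alpha\gamma_*<2$. Applying \eqref{local} from time $T$, we find $\tau_0>0$ such that $\Tm(g_\xi)\ge T+\tau_0$ for all $\xi\in\mathcal O$. By Lemma \ref{closed}, $\overline{\mathcal O}\subset\U$. Consequently $\|X_\xi\|_\infty=2$ on $\partial\mathcal O$.

Let $Y_\xi=(X_\xi-1)_+-(-X_\xi-1)_+$. This function is odd and continuous in $\xi$, and $Y_\xi\not\equiv0$ for $\xi\in\partial\mathcal O$. By the Borsuk--Ulam theorem, there exists $\xi\in\partial\mathcal O$ with
\[
\int_0^\infty Y_\xi(r)\,r^ie^{-r}dr=0,\qquad i=0,\dots,k-2 .
\]
If $Y_\xi$ changed sign at most $k-2$ times, its product with some nonzero polynomial of degree at most $k-2$ would be nonnegative, which is impossible. So it changes sign at least $k-1$ times. This is (ii).
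\end{proof}

We say that a continuous radial function $d$ \emph{has the pattern} $(\pm,k)$ if there exist $0\le r_1<\dots<r_k$ such that $\pm(-1)^{j-1}d(r_j)>0$ for all $j$. The following fact is classical \cite{M}.

\begin{lem}\label{lap}
Let $d\in C([0,T];C_0(\R^N))$ be a radial solution of $d_t=\Delta d+p(t,x)d$, classical for $t>0$, where $p$ is bounded. If $0\le t_1<t_2\le T$, then every pattern of $d(t_2)$ is a pattern of $d(t_1)$.
\end{lem}

\begin{proof}
Consider the component of $\{d\ne0\}$ in $[t_1,t_2]\times[0,\infty)$ which contains $(t_2,r_j)$. By the maximum principle it meets $\{t=t_1\}$. So it contains a path from $(t_2,r_j)$ to some point $(t_1,r_j')$. Consecutive paths are disjoint, because $d$ has opposite signs on them. Hence $r_j'<r_{j+1}'$.
\end{proof}

\begin{To}[extremal solution]\label{extremal}
Let $\psi:[0,\infty)\to(0,\infty)$ be continuous and nonincreasing. Let $\mathcal V$ be the set of global radial solutions $V$ whose initial value is continuous, compactly supported, and satisfies $|V(0,x)|\le\psi(|x|)$. There is a global radial solution $u$ with $|u_0(x)|\le\psi(|x|)$ such that
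\[
u(t,0)\ge V(t,0)\qquad\text{for all }t>0\text{ and all }V\in\mathcal V .
\]
\end{To}

\begin{proof}
Fix $T\ge1$. In Steps 1 to 3, constants may depend on $T$ and $\psi$, but not on $k$. By Theorem \ref{thupper}, there exists $M>0$ such that $\|V(T)\|_\infty\le M$ for all $V\in\mathcal V$.

\emph{Step 1: oscillating solutions.} Let $\psi_T=\max\big(\psi,(\alpha T/2)^{-1/\alpha}\big)$. For $\xi\in\R^k$, set $R_0=0$, $R_j=|\xi_1|+\dots+|\xi_j|$ and
\[
g_\xi(r)=\psi_T(r)\sum_{j=1}^k\operatorname{sign}(\xi_j)\,1_{[R_{j-1},R_j)}(r).
\]
This map is odd and continuous into $L^1(\R^N)$. Suppose that the corresponding set $\U$ is unbounded. Then some of the $g_\xi$, $\xi\in\U$, have constant sign on arbitrarily wide shells. Suitable translates of them converge weak$^\star$ to a constant of modulus at least $(\alpha T/2)^{-1/\alpha}$. The life span of this constant is at most $T/2$, which contradicts Lemma \ref{closed}.

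So Lemma \ref{alt} applies with $h\equiv M$. Let $\xi$, $u=u_\xi$ and $r_1,\dots,r_k$ be given by that lemma. Replacing $\xi$ by $-\xi$ if necessary, we may assume that $\xi_1\ge0$.

\emph{Step 2: $R_k\to\infty$ as $k\to\infty$.} Since $\|u(T)\|_\infty\le2M$, we have $\Tm(g_\xi)\ge T+c$. By \eqref{local} and Theorem \ref{thupper}, $|u|\le C$ on $[0,T]\times\R^N$. Hence $|\nabla u(T)|\le C$, and Lemma \ref{alt}(ii) gives $r_k\ge c(k-1)$. By \eqref{diff}, $|u(T)|\le Ce^{T\Delta}1_{\{|x|<R_k\}}$, which is less than $M$ for $|x|\ge R_k+C$. Thus $R_k\ge c(k-1)-C$. We now fix $k$ such that $R_k>T$.

\emph{Step 3: comparison.} Let $V\in\mathcal V$ have its initial value supported in $\{|x|\le T\}$. We claim that
\begin{equation}\label{dom}
u(t,0)\ge V(t,0),\qquad 0<t<T .
\end{equation}
Suppose that this fails at some time $t$. The difference $d=u-V$ solves a linear equation with a bounded potential, which is locally H\"older continuous for positive times. We have $d(t,0)<0$, and $d(T)$ has a pattern of length $k$ by the choice of $M$.

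Multiply $d(0)$ by a continuous radial function with values in $[0,1]$, which vanishes near the spheres $|x|=R_j$, $1\le j\le k$, and equals $1$ outside a set of small measure. Let $\tilde d$ be the solution of the same linear equation with this new initial value, which is continuous and compactly supported. If the measure is small enough, then $\tilde d(t,0)<0$ and $\tilde d(T)$ still has a pattern of length $k$.

By Lemma \ref{lap}, $\tilde d(t)$ has a pattern of length $k$. If this pattern is $(+,k)$, we add the radius $0$ and drop the last radius. So in either case $\tilde d(t)$ has the pattern $(-,k)$, and hence so does $\tilde d(0)$. But $|V(0)|\le\psi_T$, so on the shell $[R_{j-1},R_j)$ the nonzero values of $\tilde d(0)$ have the sign of $\xi_j$. Also $\tilde d(0)=0$ for $r\ge R_k$. The $k$ radii of the pattern must therefore lie in $k$ different shells. The first one lies in $[0,R_1)$, where $\tilde d(0)\ge0$. This contradiction proves \eqref{dom}.

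\emph{Step 4: passage to the limit.} Along some sequence $T\to\infty$, the initial values constructed above converge weak$^\star$ to a radial function $u_0$ with $|u_0|\le\psi$. By Lemma \ref{closed}, its solution is global, and \eqref{dom} passes to the limit for each $V\in\mathcal V$.
\end{proof}

\section{Infinite time blow-up results}\label{sblowup}

By Theorem \ref{extremal}, it is enough to find, for each large $t$, one global solution which is large at the point $(t,0)$. We obtain these solutions by rescaling those of the following proposition.

\begin{prop}\label{focus}
There exist positive constants $k_0,c_0,C_0,T_0$ with the following property. For every integer $k\ge k_0$, there are a time $t_k\in[1,T_0]$ and a global radial solution $V_k$, with smooth initial value supported in the unit ball, such that
\[
\|V_k(0)\|_\infty\le C_0k^{2/\alpha},\qquad V_k(t_k,0)\ge c_0k^{2\theta/\alpha}.
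\]
\end{prop}

The proof is carried out in forward similarity variables. Set
\[
\omega(r)=r^{N-1}e^{r^2/4},\qquad m(r)=\frac{\omega'}\omega=\frac{N-1}r+\frac r2,\qquad b=\frac2{\alpha+4}<\frac12 .
\]
Then $b(\alpha+2)=2-2b$, $b(N-1)=\gamma_*$ and $(1-2b)(N-1)=1-\delta$. In particular,
\[
\ell:=\int_0^\infty\omega^{2b-1}dr<\infty .
\]
Let $w,w'=O(e^{-r^2/4})$ and $R>0$. Since $\frac R2\int_R^\infty w^2\omega\le\int_R^\infty w^2\omega'\le-2\int_R^\infty ww'\omega$, we have
\begin{equation}\label{hardy}
\int_R^\infty w^2\omega\le\frac{16}{R^2}\int_R^\infty w'^2\omega .
\end{equation}
We first show that an almost stationary profile with large energy must be large near the origin.

\begin{lem}\label{profile}
Let $w\in C^2([0,\infty))$ with $w,w',w''=O(e^{-r^2/4})$, and set
\[
g=w''+mw'+\frac w\alpha+f(w),\qquad D=\int_0^\infty g^2\omega .
\]
Suppose that $0<\rho\le1$ and that $|w|+\rho|w'|\le\rho^{-2/\alpha}$ on $[0,\rho]$. Then
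\[
\int_0^\infty w'^2\omega\le C\big(\rho^{-\nu\delta}+D\big).
\]
\end{lem}

\begin{proof}
Let $S=\rho^{-\nu\delta}+D\ge1$. The integral over $[0,\rho]$ is at most $C\rho^{N-\nu}\le CS$.

Next we consider large $r$. Fix $\lambda$ with $\frac1{2(\alpha+2)}<\lambda<\frac14$, and let $\Pi=\frac1r\big(\frac12w'^2+F(w)\big)+\lambda ww'$. Then
\[
\frac{(\omega\Pi)'}\omega=\Big(\lambda-\frac m{2r}-\frac1{2r^2}\Big)w'^2+\Big(\frac mr-\frac1{r^2}-\lambda(\alpha+2)\Big)F(w)+\Big(\frac{w'}r+\lambda w\Big)\Big(g-\frac w\alpha\Big).
\]
Since $m/r\to1/2$, the right-hand side is at most $-cw'^2+C(g^2+w^2)$ for $r\ge C$. We integrate over $[R,\infty)$ and use \eqref{hardy}. This shows that we can fix $R=R(N,\alpha)\ge1$ such that
\begin{equation}\label{tail}
\int_R^\infty w'^2\omega\le C\big(D+|\Pi(R)|\big).
\end{equation}

On $[\rho,R]$ we use the energy associated with the classical Liouville transformation. Let
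\[
p=w'+bmw,\qquad J=\omega^{2-2b}\Big(\frac12p^2+F(w)\Big),\qquad \Gamma=b(1-b)m^2+bm'-\frac1\alpha .
\]
Then $p'=g-f(w)-(1-b)mp+\Gamma w$. Since $b(\alpha+2)=2-2b$, it follows that
\[
J'=\omega^{2-2b}\,p\,(g+\Gamma w).
\]
We have $|p|\le C\omega^{b-1}J^{1/2}$ and $|w|\le C\omega^{-b}J^{\beta/2}$. On $(0,R]$ we also have $|\Gamma|+m^2\le Cr^{-2}$, and $\int_\rho^Rr^{-2}\omega^{1-2b}\le C\rho^{-\delta}$. Hence $\bar J=\max_{[\rho,R]}J$ satisfies
\[
\bar J\le J(\rho)+C\sqrt{\bar JD}+C\rho^{-\delta}\bar J^{(1+\beta)/2}.
\]
Here $J(\rho)\le C\rho^{N-\delta-\nu}=C\rho^{-\nu\delta}$ and $(1+\beta)/2=1-1/\nu$. By Young's inequality, $\bar J\le CS$. Therefore $|\Pi(R)|\le CS$ and, since $\beta+1/\nu<1$,
\[
\int_\rho^Rw'^2\omega\le C\int_\rho^R\big(p^2+r^{-2}w^2\big)\omega\le C\ell\bar J+C\rho^{-\delta}\bar J^\beta\le CS .
\]
Together with \eqref{tail}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{focus}]
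Fix $\zeta\in C_c^\infty((0,1))$ with $\|\zeta\|_\infty=1$. For $\xi\in\R^k$, let
\[
g_\xi(x)=\sum_{j=1}^k\xi_j\,\zeta(k|x|-j+1).
\]
Then $\|g_\xi\|_\infty=\max_j|\xi_j|$ and $\|\nabla g_\xi\|_\infty\le Ck\|g_\xi\|_\infty$.

Given the solution $u$ with initial value $g_\xi$, set $s=\log(1+t)$ and $w(s,y)=(1+t)^{1/\alpha}u(t,\sqrt{1+t}\,y)$. Then
\begin{equation}\label{weq}
w_s=w_{rr}+mw_r+\frac w\alpha+f(w).
\end{equation}
By \eqref{diff} and interior estimates, $w$, $w_r$ and $w_{rr}$ are $O(e^{-r^2/4})$. This bound is uniform on bounded time intervals for uniformly bounded families of such solutions with $k$ fixed. Kavian's energy
\[
\K(s)=\int_0^\infty\Big(\frac12w_r^2-\frac{w^2}{2\alpha}-F(w)\Big)\omega\,dr
\]
satisfies $\K'=-\int_0^\infty w_s^2\omega\,dr$.

\emph{Step 1: a bound on the initial value.} Suppose that $\Tm(g_\xi)>1$, and let $M=\|g_\xi\|_\infty=|g_\xi(a)|$. Then $|g_\xi|\ge M/2$ on $\{|x-a|\le c/k\}$. We use the inequality $E\ge-C$ of Proposition \ref{morrey} with $t_1=k^{-2}$ and let $t\to0$. This gives $k^{-\nu}(Ck^2M^2-cM^{\alpha+2})\ge-C$. Hence
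\begin{equation}\label{K0}
\|g_\xi\|_\infty\le C_0k^{2/\alpha},\qquad \K(0)\le Ck^\nu .
\end{equation}

\emph{Step 2: a global solution whose energy stays large.} Let $T\ge1$ and $A>0$. By Step 1, Lemma \ref{alt} applies with
\[
h(r)=A(1+T)^{-1/\alpha}\,\omega\big(r/\sqrt{1+T}\big)^{-b}.
\]
We obtain a solution such that, at time $s=\log(1+T)$, we have $|w|\le2A\omega^{-b}$, and $|w|>A\omega^{-b}$ with alternating signs at some radii $r_1<\dots<r_k$. The function $w$ has a zero in each interval $(r_j,r_{j+1})$, and $\omega$ is increasing. So $A\le\int_{r_j}^{r_{j+1}}\omega^b|w_r|$. Summing over $j$ and using the Cauchy--Schwarz inequality, we get
\[
\int_0^\infty w_r^2\omega\ge\frac{(k-1)^2A^2}\ell,\qquad\text{while}\qquad\int_0^\infty|w|^{\alpha+2}\omega\le(2A)^{\alpha+2}\ell .
\]
By \eqref{hardy} with $R^2=32/\alpha$, and H\"older's inequality on $[0,R]$, we have $\frac1{2\alpha}\int w^2\omega\le\frac14\int w_r^2\omega+CA^2$. Thus
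\[
\K\big(\log(1+T)\big)\ge\frac{(k-1)^2A^2}{4\ell}-C\big(A^2+A^{\alpha+2}\big).
\]
Take $A=\varepsilon k^{2/\alpha}$ with $\varepsilon=\varepsilon(N,\alpha)$ small. For large $k$, the right-hand side is at least $c_1k^\nu$, with $c_1=c_1(N,\alpha)>0$. Since $\K$ is nonincreasing, the same bound holds on $[0,\log(1+T)]$.

Now let $T\to\infty$ with $k$ fixed. By \eqref{K0}, the parameters $\xi$ converge along a subsequence. By Lemma \ref{closed}, interior estimates and dominated convergence, the limit gives a global solution $V_k$ which satisfies \eqref{K0} and
\begin{equation}\label{Klow}
\K(s)\ge c_1k^\nu\qquad\text{for all }s>0 .
\end{equation}
We denote by $w_k$ the corresponding solution of \eqref{weq}.

\emph{Step 3: concentration.} Let $L\ge1$, to be chosen below. By \eqref{K0} and \eqref{Klow}, there exists $s_k\in[1,1+L]$ such that
\begin{equation}\label{Dsmall}
\int_0^\infty|\partial_sw_k(s_k)|^2\omega\le Ck^\nu/L .
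\end{equation}
Let $\lambda_k=k^{-\theta}$, so that $\lambda_k^{-\nu\delta}=k^\nu$, and let $W_k(y)=\lambda_k^{2/\alpha}w_k(s_k,\lambda_ky)$. Suppose that $L\lambda_k\le1$ and
\begin{equation}\label{Wsmall}
|W_k|+L|\nabla W_k|\le L^{-2/\alpha}\qquad\text{on }\{|y|\le L\}.
\end{equation}
Then Lemma \ref{profile} applies to $w_k(s_k)$ with $\rho=L\lambda_k$. It gives
\[
c_1k^\nu\le\K(s_k)\le C\big(L^{-\nu\delta}+L^{-1}\big)k^\nu,
\]
with $C$ independent of $L$ and $k$. We fix $L=L(N,\alpha)$ so large that this is impossible. Thus \eqref{Wsmall} fails for all large $k$.

Set $T_0=e^{1+L}$ and $t_k=e^{s_k}-1\in[e-1,T_0]$. By Theorem \ref{thupper} and \eqref{K0}, $\|V_k(t)\|_\infty\le C\lambda_k^{-2/\alpha}$ for $\frac12\le t\le T_0$. So the solutions $\lambda_k^{2/\alpha}V_k(t_k+\lambda_k^2t,\lambda_kx)$ are uniformly bounded for $-1\le t\le0$. By the Schauder estimates, $(W_k)$ is relatively compact in $C^2_{\rm loc}(\R^N)$. By \eqref{weq},
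\[
\Delta W_k+f(W_k)=-\lambda_k^2\Big(\frac12y\cdot\nabla W_k+\frac{W_k}\alpha\Big)+\lambda_k^{2+2/\alpha}\,\partial_sw_k(s_k,\lambda_ky).
\]
By \eqref{Dsmall}, the squared $L^2(\R^N)$ norm of the last term is at most $C\lambda_k^{\nu+2-N-\nu\delta}=C\lambda_k^{2-\delta}$, which tends to $0$. Hence every limit point $W$ of $(W_k)$ is a radial $C^2$ solution of $\Delta W+f(W)=0$.

If $W(0)=0$, then $W\equiv0$ by uniqueness for the radial initial value problem. In that case \eqref{Wsmall} would hold along a subsequence, which we have excluded. Therefore $\liminf_k|W_k(0)|>0$. Since
\[
V_k(t_k,0)=(1+t_k)^{-1/\alpha}k^{2\theta/\alpha}W_k(0),
\]
the proposition follows, after replacing $V_k$ by $-V_k$ if necessary.
\end{proof}

We can now prove the remaining results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thlower}]
Let $u$ be the solution given by Theorem \ref{extremal}. Fix $t>0$ and let $X=t^{1/\alpha}\psi(\sqrt t)$. Let $k$ be the largest integer such that $C_0(T_0k^2)^{1/\alpha}\le X$. If $X\ge C$ with $C$ large enough, then $k\ge k_0$ and $k^{2/\alpha}\ge cX$.

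Let $\lambda=\sqrt{t/t_k}$ and $V(s,x)=\lambda^{-2/\alpha}V_k(s/\lambda^2,x/\lambda)$. Since $1\le t_k\le T_0$, the initial value of $V$ is supported in $\{|x|\le\sqrt t\}$, and it is bounded by $C_0(T_0k^2/t)^{1/\alpha}\le\psi(\sqrt t)$. As $\psi$ is nonincreasing, $V\in\mathcal V$. Hence
\[
u(t,0)\ge V(t,0)=\lambda^{-2/\alpha}V_k(t_k,0)\ge ct^{-1/\alpha}X^\theta=c\big(t^{\gamma_*/2}\psi(\sqrt t)\big)^\theta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
(i) Choose $q>\alpha+2$ with $q\gamma<N$. Then $A_q(t,u_0)\le CKt^{-\gamma/2}$, with $C$ depending also on $\gamma$. Theorem \ref{thupper} gives $\|u(t)\|_\infty\le C(t^{-1/\alpha}+K^\theta t^\sigma)$. The second term dominates for large $t$, because $\sigma+\frac1\alpha=\theta(\frac1\alpha-\frac\gamma2)>0$.

(ii) Apply Theorem \ref{thlower} with $\psi(r)=K(1+r)^{-\gamma}$, and note that $t^{1/\alpha}\psi(\sqrt t)\to\infty$.
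\end{proof}

\begin{proof}[Proof of Corollary \ref{corLq}]
(i) We have $u_0\in L^{q_*}$. Fix $p\in(\alpha+2,q_*)$, so that $N/p>\gamma_*$. For any function $g$,
\[
A_p(t,g)\le Ct^{-\gamma_*/2}\|g\|_{q_*},\qquad A_p(t,g)\le t^{-N/(2p)}\|g\|_p .
\]
We write $u_0$ as the sum of a function which is small in $L^{q_*}$ and a bounded function with compact support. It follows that $t^{\gamma_*/2}A_p(t,u_0)\to0$, and we apply Theorem \ref{thupper}.

(ii) Choose $\gamma$ with $N/q<\gamma<\gamma_*$, and let $u$ be given by Theorem \ref{thmain}(ii) with $K$ small. By \eqref{local}, $|u(1,x)|\le CK(1+|x|)^{-\gamma}$. So $u(1)$ is an initial value with the required properties.

(iii) Here $\gamma_*=0$ and $\theta=1$. Theorem \ref{thupper} gives $\|u(t)\|_\infty\le C(t^{-1/\alpha}+A_{\alpha+3}(t,u_0))$. We have $A_{\alpha+3}(t,u_0)\le2\|u_0\|_\infty$, which proves the bound for $t\ge(2\alpha\|u_0\|_\infty^\alpha)^{-1}$. For smaller $t$ the bound follows from \eqref{local}. Finally, $A_{\alpha+3}(t,u_0)\to0$ as $t\to\infty$ if $u_0\in C_0(\R)$.
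\end{proof}

\end{document}
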